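# Matrix multiplication over $\mathbb F_2$ has rank at least $(10/3-o(1))n^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the tensor rank of $n\times n$ matrix multiplication is at least $(10/3-o(1))n^2$ over $\mathbb F_2$, and hence over $\mathbb Z$. Over $\mathbb F_3$ it exceeds $3.1n^2$ for large $n$. The best previous lower bound over any field was $3n^2-o(n^2)$. A tensor decomposition defines three linear codes. We show that, over every field, a minimal decomposition of length close to $3n^2$ forces these codes to be approximately MDS. Over $\mathbb F_2$ and $\mathbb F_3$ this is incompatible with the low-rank slices of matrix multiplication.

## 1. Introduction

Let $R_{\mathbb F}(n)$ be the least $N$ for which there are linear forms $u_i,v_i,w_i$ on $\mathbb F^{n\times n}$ with
$$\operatorname{tr}(XYZ)=\sum_{i=1}^N u_i(X)\,v_i(Y)\,w_i(Z).\tag{1}$$
This is the number of multiplications in an optimal bilinear algorithm for the product of two $n\times n$ matrices.

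### Previous results

- Brockett and Dobkin [2] proved $R_{\mathbb F}(n)\ge 2n^2-1$.
- Bshouty [3] proved $\frac52n^2-o(n^2)$ over $\mathbb F_2$, and Bläser [1] proved $\frac52n^2-3n$ over every field.
- In 2001, Shpilka [13] proved $3n^2-O(n^{5/3})$ over $\mathbb F_2$, and $\big(\frac52+\frac{3}{2(p^3-1)}\big)n^2-o(n^2)$ over $\mathbb F_p$.
- Landsberg [9], working over $\mathbb C$, proved $3n^2-o(n^2)$. Massarenti and Raviolo [11] improved the error term.

Recent progress over finite fields, such as [14], concerns small formats. To our knowledge, it has been open whether the leading constant $3$ can be exceeded over any field.

### New results

**Theorem 1.** $R_{\mathbb F_2}(n)\ge \frac{10}{3}n^2-O\big(n^2/\sqrt{\log n}\big)$.

**Theorem 2.** $R_{\mathbb F_3}(n)>3.1\,n^2$ for all sufficiently large $n$.

By reduction modulo $2$, Theorem 1 applies to all bilinear algorithms with integer coefficients. Likewise, Theorem 2 applies to coefficients in $\mathbb Z[1/2]$. The method also gives a structure theorem over all fields.

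**Theorem 3.** Fix $0<\eta<1/3$. Over any field, if (1) has minimal length and $N\le(3+\eta)n^2$, then any $s$ of the forms $u_i$ span a space of dimension at least $\min(s,n^2)-(3\eta+o(1))n^2$. The same holds for the $v_i$ and for the $w_i$.

These results concern rank, not border rank. We do not improve the constant $3$ over fields with four or more elements.

### Method

We start from the viewpoint of Byrne, Neri, Ravagnani and Sheekey [4], which builds on [2]. Each slice of a decomposed tensor has the form $U\operatorname{diag}(c)V^{\top}$, where $c$ is a codeword. In [4, §5], the Sylvester and Frobenius rank inequalities show that if $U$ and $V$ generate MDS codes, then codewords of large weight give slices of large rank. This is used there to construct rank-metric codes.

We use the implication in reverse. Matrix multiplication has many slices of negligible rank, and over $\mathbb F_2$ their codewords have average weight about $N/2$. So if $N$ is appreciably below $4n^2$, one of the other two codes is far from MDS. The main work is to show that this costs extra multiplications.

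For this we prove a support inequality for arbitrary subspaces of matrices (Theorem 3.1). Its proof uses the Koszul flattenings of Landsberg and Ottaviani [10] and the sparse-monomial argument of [1, 9, 13]. It also draws on noncommutative rank [7], whose connection with Koszul flattenings appears in [5]. The only substantial result we quote without proof is the MRRW bound, which is needed only for Theorem 2.

## 2. Decompositions as codes

Write $A,B,C$ for the three copies of $\mathbb F^{n\times n}$ containing $X,Y,Z$. We call them *factors*. Define matrices $W_i$ by $w_i(Z)=\operatorname{tr}(W_iZ)$. Then (1) says
$$XY=\sum_i u_i(X)v_i(Y)W_i.\tag{2}$$

Call (1) *reduced* if each of the families $(v_i\otimes w_i)_i$, $(w_i\otimes u_i)_i$, $(u_i\otimes v_i)_i$ is linearly independent. A decomposition of minimal length is reduced, because a linear relation lets us absorb one term into the others. A reduced decomposition stays reduced over any extension field.

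The *support* of $X\in A$ is $\operatorname{supp}X=\{i:u_i(X)\ne0\}$. The support of a subspace is the union of the supports of its elements. For $S\subseteq\{1,\dots,N\}$, put
$$r_A(S)=\dim\operatorname{span}\{u_i:i\in S\}.$$
We use the analogous notation in $B$ and $C$. These ranks do not change under field extension.

**Lemma 2.1.** If $Z\in C$ has support $S$, then $r_A(S)+r_B(S)\le |S|+n\operatorname{rk}Z$.

*Proof.* The bilinear form $(X,Y)\mapsto\operatorname{tr}(XYZ)$ has rank $n\operatorname{rk}Z$. Its matrix is $U\Delta V^\top$, where $U$ and $V$ have columns $u_i$ and $v_i$ for $i\in S$, and $\Delta=\operatorname{diag}(w_i(Z))_{i\in S}$ is invertible. Apply Sylvester's rank inequality. ∎

## 3. The support inequality

In Sections 3 and 4, the field is **infinite** and (1) is **reduced**. For a set $E$ of indices, put
$$\lambda(E)=|E|-r_B(E)-r_C(E).$$

**Theorem 3.1.** There is $\varepsilon=O(1/\sqrt{\log n})$, depending only on $n$, with the following property. Every subspace $L\subseteq A$ has a subspace $L^\circ$ such that
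$$\dim L^\circ\ge\dim L-\varepsilon n^2\qquad\text{and}\qquad\lambda(\operatorname{supp}L^\circ)\ge\dim L-\varepsilon n^2.$$

We first choose $L^\circ$ so that its Koszul flattenings have nearly the largest rank that its zero blocks allow. We then find a small subspace of $L^\circ$ whose support has $\lambda\ge-o(n^2)$. Finally we show that each remaining dimension increases $\lambda$ by at least one.

### 3.1. Choosing $L^\circ$

For a space $\mathcal S$ of linear maps and a subspace $P$ of their domain, let $\mathcal SP$ be the span of all $Ty$ with $T\in\mathcal S$ and $y\in P$. We have
$$\dim\mathcal S(P+P')+\dim\mathcal S(P\cap P')\le\dim\mathcal SP+\dim\mathcal SP'.\tag{3}$$
Hence, for $c>0$, the minimizers of $\operatorname{codim}P+c\dim\mathcal SP$ are closed under sums. In particular there is a largest minimizer.

**Lemma 3.2.** Let $\mathcal S\subseteq\operatorname{Hom}(V_1,V_2)$ be a linear space with maximum rank $\rho$. There are a subspace $\mathcal S'\subseteq\mathcal S$ of codimension at most $\rho$ and a subspace $P\subseteq V_1$ with
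$$\operatorname{codim}P+\dim\mathcal S'P\le\rho .$$

*Proof.* We use an observation of Flanders [6]: if $T\in\mathcal S$ has rank $\rho$, then $\mathcal S\ker T\subseteq\operatorname{im}T$. To see this, choose bases with $T=\operatorname{diag}(I_\rho,0)$. For $T'\in\mathcal S$ and $k,l>\rho$, the minor of $T+sT'$ on rows $1,\dots,\rho,k$ and columns $1,\dots,\rho,l$ is $sT'_{kl}+O(s^2)$. It vanishes identically, so $T'_{kl}=0$.

Now induct on $\rho$, and fix $T\in\mathcal S$ of rank $\rho$. If $\mathcal S\ker T=0$, take $\mathcal S'=\mathcal S$ and $P=\ker T$. Otherwise choose $\xi\in\ker T$ such that $Q=\mathcal S\xi$ has dimension $d\ge1$.

The space $\mathcal S_1=\{T'\in\mathcal S:T'\xi=0\}$ has codimension $d$ and contains $T$. Its elements of rank $\rho$ are therefore Zariski dense in it. By the observation, the image of each of them contains $Q$. So if $\pi:V_2\to V_2/Q$ is the projection, then $\pi\mathcal S_1$ has maximum rank $\rho-d$.

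Apply the induction hypothesis to $\pi\mathcal S_1$, and let $\mathcal S'\subseteq\mathcal S_1$ be the preimage of the resulting subspace. It has codimension at most $d+(\rho-d)$ in $\mathcal S$, and $\dim\mathcal S'P\le\dim\pi\mathcal S'P+d$. ∎

Fix an integer $t\ge2$ and put $j=t^2$. Let $H$ be a vector space with basis $e_1,\dots,e_j$. Write $\Lambda^p=\Lambda^pH$ and $m_p=\binom jp$. For $\mathbf X=\sum_l e_l\otimes X_l\in H\otimes A$ and $0\le p\le j-1$, the *Koszul flattening* is
$$\mathbf X_p:\Lambda^p\otimes\mathbb F^n\to\Lambda^{p+1}\otimes\mathbb F^n,\qquad \omega\otimes y\mapsto\sum_l(e_l\wedge\omega)\otimes X_ly .$$
For $L\subseteq A$, define
$$\rho_p(L)=\max_{\mathbf X\in H\otimes L}\operatorname{rk}\mathbf X_p,\qquad g_p(L)=\min_{P\subseteq\mathbb F^n}\big(m_p\operatorname{codim}P+m_{p+1}\dim LP\big).$$
Both numbers lie in $[0,m_pn]$, and neither increases when $L$ is replaced by a subspace.

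**Lemma 3.3.** Every $L\subseteq A$ has a subspace $L^\circ$ of codimension at most $j4^jn^{3/2}$ such that $\rho_p(L^\circ)\ge g_p(L^\circ)-\sqrt n$ for all $p$.

*Proof.* We first show that for each $p$ there is $L_1\subseteq L$ of codimension at most $j2^jn$ with $g_p(L_1)\le\rho_p(L)$.

Apply Lemma 3.2 to $\mathcal S(L)=\{\mathbf X_p:\mathbf X\in H\otimes L\}$, obtaining $\mathcal S'$. Put
$$L_1=\{X\in L:(e_l\otimes X)_p\in\mathcal S'\text{ for all }l\}.$$
This has codimension at most $j\rho_p(L)\le j2^jn$, and $\mathcal S(L_1)\subseteq\mathcal S'$. So the function
$$f(\mathbf P)=\operatorname{codim}\mathbf P+\dim\mathcal S(L_1)\mathbf P,\qquad \mathbf P\subseteq\Lambda^p\otimes\mathbb F^n,$$
has minimum at most $\rho_p(L)$.

The function $f$ is invariant under $\mathrm{GL}(H)$, so its largest minimizer $\mathbf P$ is invariant too. Diagonal matrices act by distinct characters on the standard basis vectors $e_I$ of $\Lambda^p$, so $\mathbf P=\bigoplus_I e_I\otimes P_I$. Permutation matrices show that all $P_I$ equal one space $P$. Then $\mathcal S(L_1)\mathbf P=\Lambda^{p+1}\otimes L_1P$, and so $g_p(L_1)\le f(\mathbf P)\le\rho_p(L)$.

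Now, as long as $\rho_p(L)<g_p(L)-\sqrt n$ for some $p$, replace $L$ by the corresponding $L_1$. Each replacement lowers $\sum_pg_p(L)$ by more than $\sqrt n$. This sum starts at no more than $2^jn$, so there are at most $2^j\sqrt n$ replacements. ∎

### 3.2. Combining the Koszul flattenings of all degrees

Let $D$ be a finite set, and let $x_i\in H$ be nonzero for each $i\in D$. For a code $\mathcal C\subseteq\mathbb F^D$, define
$$\mathcal M_p(\mathcal C)=\operatorname{span}\{(c_i\,x_i\wedge\omega)_{i\in D}:c\in\mathcal C,\ \omega\in\Lambda^p\}\subseteq(\Lambda^{p+1})^D .$$
Note that $\dim\mathcal M_0(\mathcal C)=\dim\mathcal C$. The next lemma is a linear version of the local LYM inequality.

**Lemma 3.4.** The ratio $\dim\mathcal M_p(\mathcal C)/\binom{j-1}p$ is nondecreasing for $0\le p\le j-1$.

*Proof.* Choose a hyperplane $H_0\subset H$ containing no $x_i$, with basis $f_1,\dots,f_{j-1}$. The map $\omega\mapsto x_i\wedge\omega$ is an isomorphism $\Lambda^pH_0\to x_i\wedge\Lambda^p$. Through these isomorphisms, regard $\mathcal M_p=\mathcal M_p(\mathcal C)$ as a subspace of $(\Lambda^pH_0)^D$. Then $\mathcal M_p\wedge H_0\subseteq\mathcal M_{p+1}$.

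The standard basis of $(\Lambda^pH_0)^D$ is indexed by pairs $(i,I)$, where $i\in D$ and $I$ is a $p$-subset of $\{1,\dots,j-1\}$. Order the pairs first by $i$ and then by $\sum_{l\in I}2^l$. Let $\mathcal U_p$ be the set of leading pairs of nonzero elements of $\mathcal M_p$, so that $|\mathcal U_p|=\dim\mathcal M_p$.

If $(i,I)\in\mathcal U_p$ and $l\notin I$, then wedging with $f_l$ shows that $(i,I\cup\{l\})\in\mathcal U_{p+1}$. Double counting gives $(j-1-p)|\mathcal U_p|\le(p+1)|\mathcal U_{p+1}|$, which is the claim. ∎

**Lemma 3.5.** Suppose $\mathbf X=\sum_le_l\otimes X_l\in H\otimes L$ satisfies $\operatorname{rk}\mathbf X_p\ge g_p(L)-\sqrt n$ for all $p$. Let $D=\bigcup_l\operatorname{supp}X_l$. Then
$$\lambda(D)\ge-7n^2/t-jn^{3/2}.$$

*Proof.* **Step 1: a filtration.** Put $c_p=m_{p+1}/m_p=(j-p)/(p+1)$, which decreases with $p$. Let $P_p\subseteq\mathbb F^n$ be the largest minimizer of $\operatorname{codim}P+c_p\dim LP$. Write $\alpha_p=\dim P_p$ and $\beta_p=\dim LP_p$.

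These spaces are nested, as in a Harder–Narasimhan filtration. Indeed, let $P=P_{p-1}$ and $P'=P_p$. The minimality of $P$ and (3) give
$$\begin{aligned}\dim(P+P')-\dim P'&=\dim P-\dim(P\cap P')\\&\ge c_{p-1}\big(\dim LP-\dim L(P\cap P')\big)\\&\ge c_p\big(\dim L(P+P')-\dim LP'\big).\end{aligned}$$
So $P+P'$ is also a minimizer for $c_p$, and $P\subseteq P'$.

Comparing the minimizers $P_{p-1}$, $P_{t-1}$, $P_{j-1}$ with $P_p$, $0$, $\mathbb F^n$ respectively, we obtain
$$\alpha_p-\alpha_{p-1}\le c_{p-1}(\beta_p-\beta_{p-1}),\qquad \beta_{t-1}\le\frac n{c_{t-1}}\le\frac{2n}t,\qquad n-\alpha_{j-1}\le\frac nj.\tag{4}$$

**Step 2: factoring the flattenings.** For $i\in D$, put $x_i=\sum_lu_i(X_l)e_l\neq0$. Let $\mathcal C_s\subseteq\mathbb F^D$ consist of the vectors $(v_i(Y))_{i\in D}$ for which all columns of $Y$ lie in $P_s$. Write $\mathcal M^s_p=\mathcal M_p(\mathcal C_s)$, so that $\mathcal M_p^{s-1}\subseteq\mathcal M_p^s$.

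Define $\Psi:(\Lambda^{p+1})^D\to\Lambda^{p+1}\otimes\mathbb F^{n\times n}$ by $\Psi((\omega_i)_i)=\sum_i\omega_i\otimes W_i$. By (2),
$$\Psi\big((v_i(Y)\,x_i\wedge\omega)_i\big)=\sum_l(e_l\wedge\omega)\otimes X_lY.$$
The right side is $\mathbf X_p$ applied to each of the $n$ columns of $\omega\otimes Y$. Therefore
$$\dim\Psi(\mathcal M_p^s)=n\dim\mathbf X_p(\Lambda^p\otimes P_s)\le n\,m_{p+1}\beta_s.\tag{5}$$
For $s=p$ this is nearly an equality. Since $g_p(L)=m_p(n-\alpha_p)+m_{p+1}\beta_p$, the hypothesis gives
$$\dim\Psi(\mathcal M_p^p)\ge n\big(\operatorname{rk}\mathbf X_p-m_p(n-\alpha_p)\big)\ge n\,m_{p+1}\beta_p-n^{3/2}.$$
Together with (5) for $s=p-1$, this yields
$$\dim\mathcal M_p^p\ge\dim\mathcal M_p^{p-1}+n\,m_{p+1}(\beta_p-\beta_{p-1})-n^{3/2}.\tag{6}$$

**Step 3: telescoping.** Put $d_p=\dim\mathcal M_p^p/\binom{j-1}p$. Divide (6) by $\binom{j-1}p$ and apply Lemma 3.4 to $\mathcal C_{p-1}$. This gives
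$$d_p\ge d_{p-1}+\frac{j}{p+1}\,n(\beta_p-\beta_{p-1})-n^{3/2}.$$
Let $\delta_p=(\alpha_p-\alpha_{p-1})+(\beta_p-\beta_{p-1})\ge0$. By (4), $\delta_p\le\frac{j+1}p(\beta_p-\beta_{p-1})$. For $p\ge t$ we have $\frac{jp}{(j+1)(p+1)}\ge1-\frac2t$, so
$$d_p\ge d_{p-1}+(1-2/t)\,n\delta_p-n^{3/2}.$$

Lemma 3.4 also gives $d_{t-1}\ge\dim\mathcal C_{t-1}\ge r_B(D)-n(n-\alpha_{t-1})$. Sum over $t\le p\le j-1$, using $\sum_p\delta_p\le2n$ and then (4):
$$\begin{aligned}d_{j-1}&\ge r_B(D)-n(n-\alpha_{j-1})+n(\beta_{j-1}-\beta_{t-1})-4n^2/t-jn^{3/2}\\&\ge r_B(D)+n\beta_{j-1}-7n^2/t-jn^{3/2}.\end{aligned}$$

For $p=j-1$ we have $\Lambda^{p+1}\cong\mathbb F$, so $\Psi$ is a map on $\mathbb F^D$ of rank $r_C(D)$. By (5),
$$d_{j-1}=\dim\mathcal M_{j-1}^{j-1}\le|D|-r_C(D)+n\beta_{j-1}.$$
Comparing the two bounds on $d_{j-1}$ proves the lemma. ∎

### 3.3. Gaining one for each dimension

The *row span* of a space of matrices is the span of all rows of all its elements. The *column span* is defined likewise.

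**Lemma 3.6.** Let $L_0\subseteq A$, let $k\in\operatorname{supp}L_0$, and let $L_1=L_0\cap\ker u_k$. If $L_0$ and $L_1$ have the same row span and the same column span, then
$$\lambda(\operatorname{supp}L_0)\ge\lambda(\operatorname{supp}L_1)+1.$$

*Proof.* Let $E=\operatorname{supp}L_1$ and $D=\operatorname{supp}L_0\setminus E$. Then $k\in D$. Choose $X\in L_0\setminus L_1$. Since $u_i(X)\ne0$ for all $i\in D$, the form
$$\langle y,z\rangle=\sum_{i\in D}u_i(X)y_iz_i$$
on $\mathbb F^D$ is nondegenerate.

Let $\mathcal V\subseteq\mathbb F^D$ be the image of $B$ under $(v_i)_{i\in D}$. Let $\mathcal V_1\subseteq\mathcal V$ be the image of those $Y$ whose support avoids $E$. Define $\mathcal W_1\subseteq\mathcal W$ in the same way from $C$. Then
$$\lambda(E\cup D)-\lambda(E)=|D|-\dim\mathcal V_1-\dim\mathcal W_1.\tag{7}$$

If the support of $Y$ avoids $E$, then $L_1Y=0$ by (2). The row spans agree, so $XY=0$. By (1), $\mathcal V_1\perp\mathcal W$. Using column spans, we get $\mathcal V\perp\mathcal W_1$ in the same way.

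Suppose (7) is at most zero. Then the inclusions $\mathcal W_1\subseteq\mathcal W\subseteq\mathcal V_1^\perp$ are equalities, so $\mathcal V\perp\mathcal W$. This means $\sum_{i\in D}u_i(X)\,v_i\otimes w_i=0$, which contradicts reducedness. ∎

*Proof of Theorem 3.1.* We may assume $n$ is large. Take $t=\lfloor\frac13\sqrt{\log_2n}\rfloor$, so that $4^j\le n^{2/9}$. Let $L^\circ$ be given by Lemma 3.3.

Choose indices $I$ such that $(u_i)_{i\in I}$ restricts to a basis of $(L^\circ)^*$, and let $(G_i)_{i\in I}$ be the dual basis of $L^\circ$. For $J\subseteq I$, put $L_J=\operatorname{span}\{G_i:i\in J\}$.

Write $\mathbf X=\sum_{l,i}\gamma_{li}\,e_l\otimes G_i$ with indeterminates $\gamma_{li}$. For each $p$, choose a nonzero minor of $\mathbf X_p$ of order $\rho_p(L^\circ)$, and one monomial occurring in it. Together these monomials involve at most $\sum_p\rho_p(L^\circ)\le2^jn$ indices $i$. Add at most $2n$ further indices to obtain a set $J$ for which $L_J$ has the same row and column spans as $L^\circ$.

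The chosen minors remain nonzero polynomials on $H\otimes L_J$. So a general $\mathbf X\in H\otimes L_J$ satisfies the hypothesis of Lemma 3.5 for $L^\circ$, and has $\bigcup_l\operatorname{supp}X_l=\operatorname{supp}L_J$. Hence
$$\lambda(\operatorname{supp}L_J)\ge-7n^2/t-jn^{3/2}.$$
Now add the elements of $I\setminus J$ one at a time. Lemma 3.6 applies at each step, so
$$\lambda(\operatorname{supp}L^\circ)\ge\dim L^\circ-(2^j+2)n-7n^2/t-jn^{3/2}.$$
Finally, $\dim L^\circ\ge\dim L-j4^jn^{3/2}$. All error terms are $O(n^2/\sqrt{\log n})$. ∎

## 4. Subspaces with disjoint supports

Order the factors cyclically, $A\to B\to C\to A$. Since the trace is cyclic, Theorem 3.1 holds in each factor. Assume $n$ is large, and put
$$K=N/n^2,\qquad [L]=\dim L/n^2 .$$
Let $\operatorname{row}(L)$ and $\operatorname{col}(L)$ be the dimensions of the row and column spans of $L$, divided by $n$. Then $[L]\le\operatorname{row}(L)\operatorname{col}(L)$.

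For each subspace $L$ of a factor, fix $L^\circ$ as in Theorem 3.1, and put $E(L)=\operatorname{supp}L^\circ$. Let $L^+$ be the space of all matrices in the next factor whose support avoids $E(L)$. Define $L^-$ in the same way in the previous factor. Theorem 3.1 then reads
$$|E(L)|/n^2\ge2+[L]-[L^+]-[L^-]-\varepsilon.\tag{8}$$

Suppose $M$ lies in the factor after that of $L$, and their supports are disjoint. Then $LM=0$ by (1), so
$$\operatorname{row}(L)+\operatorname{col}(M)\le1.\tag{9}$$
In particular, $\operatorname{row}(L^\circ)\le1-[L^+]$ and $\operatorname{col}(L^\circ)\le1-[L^-]$. Hence
$$[L]-\varepsilon\le\operatorname{col}(L^\circ)(1-[L^+]),\qquad [L]-\varepsilon\le\operatorname{row}(L^\circ)(1-[L^-]).\tag{10}$$
So $[L^\pm]\le1-[L]+\varepsilon$, and (8) gives
$$|E(L)|/n^2\ge3[L]-3\varepsilon.\tag{11}$$
Taking $L=A$ gives $K\ge3-3\varepsilon$, in every characteristic.

To go further, let $a$ be the maximum of $\min([L],[M])$ over all pairs of subspaces $L,M$ of *different* factors with *disjoint* supports. By definition,
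$$[L]>a+\varepsilon\quad\Longrightarrow\quad[L^+]\le a\ \text{ and }\ [L^-]\le a.\tag{12}$$

**Proposition 4.1.** If $K<\frac{10}3-8\varepsilon$, then $a<\frac13$ and
$$(1-a)\sqrt a\le K-3+5\varepsilon+\sqrt\varepsilon.$$

*Proof.* If $a\le\varepsilon$, this follows from $K\ge3-3\varepsilon$. So assume $a>\varepsilon$, and put $\kappa=4-K>\frac23+8\varepsilon$.

Call $(L,M)$ a *closed pair* if $M$ lies in the factor after that of $L$, the sets $E(L)$ and $E(M)$ are disjoint, and
$$[L],[M]\ge a,\qquad[L^+]\le[M]+\varepsilon,\qquad[M^-]\le[L]+\varepsilon.$$
For a closed pair, adding (8) for $L$ and for $M$ gives
$$[L^-]+[M^+]\ge\kappa-4\varepsilon.\tag{13}$$

**Step 1: a closed pair exists.** If $[L]=a$ and $[L^+]>a+\varepsilon$, then $(L,L^+)$ is closed by (12). Likewise, if $[L]=a$ and $[L^-]>a+\varepsilon$, then $(L^-,L)$ is closed.

Choose $L_0,M_0$ with disjoint supports and $[L_0]=[M_0]=a$, with $M_0$ in the factor after that of $L_0$. If one of the four numbers $[L_0^\pm],[M_0^\pm]$ exceeds $a+\varepsilon$, the previous paragraph gives a closed pair. Otherwise $(L_0,M_0)$ is itself closed.

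**Step 2: $a<1/3$.** For a closed pair, (10), Cauchy–Schwarz, (9) and (13) give
$$2\sqrt{a-\varepsilon}\le\sqrt{\operatorname{row}(L^\circ)(1-[L^-])}+\sqrt{\operatorname{col}(M^\circ)(1-[M^+])}\le\sqrt{2-\kappa+4\varepsilon}.$$
Thus $4a\le2-\kappa+8\varepsilon<\frac43$. It follows also that
$$\kappa>2a+8\varepsilon.\tag{14}$$

**Step 3: a subspace with two large neighbours.** If all four numbers in Step 1 were at most $a+\varepsilon$, then (13) would give $\kappa\le2a+6\varepsilon$, contrary to (14). So there is a subspace $L$ with $[L]=a$ for which one of $[L^\pm]$ exceeds $a+\varepsilon$.

Suppose $[L^+]>a+\varepsilon$. Then $[L^{++}]\le a$ by (12). Applying (13) to $(L,L^+)$ and using (14), we get
$$[L^-]\ge\kappa-4\varepsilon-a>a+\varepsilon.$$
The other case is symmetric. So both $[L^\pm]$ exceed $a+\varepsilon$, and both $(L^-,L)$ and $(L,L^+)$ are closed. By (12) and (13),
$$[L^{++}],[L^{--}]\le a,\qquad[L^{--}]+[L^-]+[L^+]+[L^{++}]\ge2\kappa-8\varepsilon.\tag{15}$$

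**Step 4: the spans of $L^\circ$ are small.** By (9), $\operatorname{row}(L^\circ)\le1-\operatorname{col}((L^+)^\circ)$. Multiply by $1-[L^{++}]\ge1-a$ and apply (10) to $L^+$. This gives
$$(1-a)\operatorname{row}(L^\circ)\le1-[L^{++}]-[L^+]+\varepsilon.$$
Symmetrically,
$$(1-a)\operatorname{col}(L^\circ)\le1-[L^{--}]-[L^-]+\varepsilon.$$
By (15), the right sides sum to at most $2(K-3)+10\varepsilon$. On the other hand,
$$\operatorname{row}(L^\circ)+\operatorname{col}(L^\circ)\ge2\sqrt{[L^\circ]}\ge2\sqrt{a-\varepsilon}\ge2\sqrt a-2\sqrt\varepsilon.$$
The proposition follows. ∎

Low-rank slices give a lower bound on $a$. For $Z\in C$, write $\mu(Z)=|\operatorname{supp}Z|/n^2$.

**Lemma 4.2.** If $Z\in C$ has rank at most $\sigma n$ and $\mu=\mu(Z)$, then
$$a\ge\min\Big\{1-\frac{\mu+\sigma}2,\ \frac{3-K}2+\frac{\mu-\sigma}4\Big\}-\varepsilon.$$

*Proof.* By Lemma 2.1, one of $A,B$ contains a subspace $L$ with $[L]\ge1-(\mu+\sigma)/2$ whose support avoids $\operatorname{supp}Z$. Then $|E(L)|/n^2\le K-\mu$, so (8) gives
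$$[L^+]+[L^-]\ge3-K+(\mu-\sigma)/2-\varepsilon.$$
Use $L^\circ$ and the larger of $L^\pm$ in the definition of $a$. ∎

## 5. Proofs of the main theorems

In each proof we take a decomposition of minimal length over the given field, and apply Section 4 over its algebraic closure. We use the fact that $(1-x)\sqrt x$ is increasing on $[0,1/3]$.

### Proof of Theorem 1

Suppose $K<\frac{10}3-8\varepsilon$ for arbitrarily large $n$. We claim there is $Z\in\mathbb F_2^{n\times n}$ with
$$\operatorname{rk}Z\le\lceil\log_2n\rceil,\qquad\tfrac32-o(1)\le\mu(Z)\le\tfrac K2+o(1).\tag{16}$$

Call an index $i$ *heavy* if the form $w_i$ occurs at least $n$ times in (1), and *light* otherwise. There are at most $N/n\le4n$ distinct heavy forms. Their common kernel $L\subseteq C$ has $[L]\ge1-4/n$ and is supported on light indices. By (11), the number $N'$ of light indices is at least $(3-o(1))n^2$.

Let $Z=\sum_{k=1}^s y_kz_k^\top$, where $s=\lceil\log_2n\rceil$ and the vectors $y_k,z_k\in\mathbb F_2^n$ are independent and uniform. For every nonzero binary matrix $W$,
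$$\mathbb E\,(-1)^{\operatorname{tr}(WZ)}=2^{-s\operatorname{rk}W}\in(0,1/n].$$
In particular, $\mathbb E|\operatorname{supp}Z|\le N/2$. By Markov's inequality, $|\operatorname{supp}Z|\le N/2+n^{7/4}$ with probability $\Omega(n^{-1/4})$.

Put $\Sigma=\sum_{i\text{ light}}(-1)^{w_i(Z)}$. Separating pairs of equal forms from pairs of distinct forms gives
$$\mathbb E\,\Sigma^2\le Nn+N^2/n=O(n^3).$$
So $|\Sigma|>n^{7/4}$ has probability $O(n^{-1/2})$. For large $n$, some $Z$ therefore satisfies both $|\operatorname{supp}Z|\le N/2+n^{7/4}$ and $|\Sigma|\le n^{7/4}$. Since $|\operatorname{supp}Z|\ge(N'-\Sigma)/2$, this proves (16).

Lemma 4.2 and $K<10/3$ now give
$$a\ge\min\{\tfrac16,\tfrac5{24}\}-o(1)=\tfrac16-o(1).$$
By Proposition 4.1, $a<1/3$ and
$$K-3\ge\tfrac56\sqrt{\tfrac16}-o(1)=\sqrt{\tfrac{25}{216}}-o(1).$$
But $K-3<\frac13=\sqrt{\frac{24}{216}}$, a contradiction. Hence $K\ge\frac{10}3-8\varepsilon$ for all large $n$. ∎

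### Proof of Theorem 2

We use the first McEliece–Rodemich–Rumsey–Welch bound [12] in its ternary form [8, §2.10]. For $0<\delta<2/3$, ternary codes with length tending to infinity and relative distance at least $\delta$ have rate at most
$$h_3\!\left(\frac{2-\delta-2\sqrt{2\delta(1-\delta)}}{3}\right)+o(1),$$
where $h_3(x)=x\log_32-x\log_3x-(1-x)\log_3(1-x)$. At $\delta=0.57$ the argument of $h_3$ is below $0.01$, and $h_3(0.01)<0.058$.

Suppose $K\le3.1$ for arbitrarily large $n$. Since $0.989\sqrt{0.011}>0.103$, Proposition 4.1 gives $a<0.011$ for large $n$.

Let $\mathcal Z\subseteq C$ be the $\mathbb F_3$-space of ternary matrices that vanish outside their first $\lfloor n/5\rfloor$ rows. No $Z\in\mathcal Z$ has $0.5\le\mu(Z)\le1.77$, because Lemma 4.2 with $\sigma=0.2$ would give $a\ge0.015-\varepsilon$.

This gap implies that $\mathcal Z_0=\{Z\in\mathcal Z:\mu(Z)<0.5\}$ is closed under addition, so it is a subspace. The average weight of a ternary linear code is two thirds of the size of its support. Hence $|\operatorname{supp}\mathcal Z_0|<0.75n^2$.

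The matrices in $A$ whose support avoids $\operatorname{supp}\mathcal Z_0$ thus form a space of dimension greater than $0.25n^2$. By the definition of $a$, it follows that $[\mathcal Z_0]\le a<0.011$.

For large $n$, a complement of $\mathcal Z_0$ in $\mathcal Z$ has dimension at least $0.188n^2$. Its nonzero elements all have $\mu(Z)>1.77$. Map it into $\mathbb F_3^N$ by $(w_i)_i$, and pad with zeros to length $\lfloor3.1n^2\rfloor$. The resulting code has rate above $0.06$ and relative distance above $0.57$. This contradicts the MRRW bound. ∎

### Proof of Theorem 3

For large $n$, Proposition 4.1 gives $a\le\frac94\eta^2+o(1)\le\eta$. Let $S$ be a set of $s$ indices, and let $L\subseteq A$ consist of the matrices whose support avoids $S$. Then $r_A(S)=(1-[L])n^2$.

If $[L]\le a+\varepsilon$, then $r_A(S)\ge(1-\eta-\varepsilon)n^2$. Otherwise (8) and (12) give
$$K-s/n^2\ge2+[L]-2a-\varepsilon,$$
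and so $r_A(S)\ge s-(3\eta+\varepsilon)n^2$. The other two factors are symmetric. ∎
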